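\documentclass[oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=a4paper,margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\hgt}{\operatorname{ht}}
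\newcommand{\sign}{\operatorname{sign}}
\newcommand{\re}{\operatorname{Re}}

\title[Compactifications of homology cells in large dimension]{Fujita's conjecture on compactifications of homology cells in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fujita conjectured in 1980 that a compact K\"ahler manifold containing a smooth divisor with contractible complement is a projective space. Li and Peternell proved this in dimensions $n\not\equiv 3 \pmod 4$. We prove it in every sufficiently large dimension. We also show that a Fano manifold of large even dimension $n$, with the integral cohomology ring of $\p^n$ and index at least $n^\varepsilon$, is $\p^n$.

Both results come from a rigidity property of the Riemann--Roch formula: the Hilbert series of such a Fano manifold, in either parity of $n$, has a cyclotomic numerator. To establish it we prove the bound $h^0(X,L^k)\le (L^n)(k+O(n\log\log n))^n/n!$ for every polarized manifold, and combine it with a Hankel determinant argument and the zero-free half-plane for Dedekind zeta functions obtained by Cureton and Thorner.
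\end{abstract}

\maketitle

\section{Introduction}

One of the first applications of the Hirzebruch--Riemann--Roch theorem was to recognize projective space from its topology. Hirzebruch and Kodaira \cite{HK57}, with a final step supplied by Yau \cite{Yau77}, showed that a compact K\"ahler manifold diffeomorphic to $\p^n$ is biholomorphic to it. Their argument reads off the Hilbert polynomial from the Pontryagin classes. When only the cohomology ring is given, the Pontryagin classes are unknown, and their number grows with $n$.

This is the situation in Hirzebruch's problem on compactifications of $\C^n$ \cite[Problem 27]{Hir54} and in its extension to homology cells by van de Ven \cite{vdV62}. Fujita \cite{Fuj80} organized these problems into three conjectures.
\begin{enumerate}
\item[$(A_n)$] If $M$ is a compact K\"ahler $n$-fold and $D\subset M$ is a smooth divisor with contractible complement, then $M\cong\p^n$ and $D$ is a hyperplane.
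\item[$(B_n)$] The same conclusion holds if $M$ is projective, $D$ is smooth and ample, and the map $H_k(D,\Z)\to H_k(M,\Z)$ is bijective for $k\le 2n-2$.
\item[$(C_n)$] A Fano $n$-fold with the integral cohomology ring of $\p^n$ is isomorphic to $\p^n$.
\end{enumerate}
He showed that $(C_n)$ implies $(B_n)$ and $(B_{n+1})$, and that $(B_n)$ implies $(A_n)$. Conjecture $(C_n)$ holds for $n\le 6$ by the work of Fujita and of Libgober and Wood \cite{LW90}, who solve the equations on the Chern numbers one dimension at a time; Debarre \cite{Deb15} surveys this method and obtains partial results for $n=7$. Li and Zhou \cite{LZ24} proved $(A_n)$ under the additional assumption that $M\setminus D$ is biholomorphic to $\C^n$. Peternell \cite{Pet24} proved $(B_n)$ for even $n$, and Li and Peternell \cite{LP25} extended this to all $n\not\equiv 3\pmod 4$. In the remaining residue class they are left with a hypothetical Fano manifold of index $(n+1)/2$. Our main result excludes it in all but finitely many dimensions.

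\begin{theorem}[Theorem \ref{thm:cells}]\label{intro:cells}
There is an integer $n_0$ such that $(A_n)$ and $(B_n)$ hold for all $n\ge n_0$.
\end{theorem}

We deduce this from the following case of $(C_n)$, applied to the boundary divisor.

\begin{theorem}[Theorem \ref{thm:even}]\label{intro:even}
Let $\varepsilon>0$, and let $n$ be even and sufficiently large in terms of $\varepsilon$. Then a Fano $n$-fold with the integral cohomology ring of $\p^n$ and index at least $n^\varepsilon$ is isomorphic to $\p^n$.
\end{theorem}

The parity of $n$ is used only at the last step, where we compute the signature. Most of the work goes into a description of the Hilbert series, or equivalently of the Pontryagin classes.

\begin{theorem}[Theorem \ref{thm:cyclotomic}]\label{intro:cyclotomic}
Let $\varepsilon>0$, and let $n$ be sufficiently large in terms of $\varepsilon$. Let $M$ be a Fano $n$-fold with the integral cohomology ring of $\p^n$ and index at least $n^\varepsilon$, and let $L$ be the ample generator of its Picard group. Then
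\[
(1-z)^{n+1}\sum_{k\ge0}h^0(M,L^k)z^k
\]
is a product of cyclotomic polynomials.
\end{theorem}

The reason is as follows. To recover the Chern character of $M$ from the Hilbert series one has to divide by Bernoulli numbers, and the result must satisfy Schwarzenberger's integrality conditions \cite[Appendix One]{Hir66}. For large $n$ this is very restrictive, provided that the Hilbert function is not too large. The estimate we need holds for all polarized manifolds.

\begin{theorem}[Theorem \ref{thm:hilbert}]\label{intro:hilbert}
Let $L$ be an ample line bundle on a smooth complex projective variety $X$ of dimension $n\ge3$, and put $t_n=n(\log\log n+2.34)$. Then for all $k\ge0$,
\[
h^0(X,L^k)\le \frac{(L^n)}{n!}\,(k+t_n)^n .
\]
\end{theorem}

Upper bounds with the correct leading term go back to Koll\'ar and Matsusaka \cite{KM83}; see also \cite{YZ14}. What matters for us is that the shift $t_n$ is almost linear in $n$. It comes from the log canonical centers constructed by Ghidelli and Lacini \cite{GL21}, following Helmke \cite{Hel97}. We pass from these centers to sections by reduction modulo $p$ and separation of Frobenius jets, a notion studied by Musta\c{t}\u{a} and Schwede \cite{MS14}. Dinh and H\`a \cite{DH26} use Frobenius in a related way to compare Hilbert functions of fat points.

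Given Theorem \ref{intro:hilbert}, we produce a short linear recurrence for the even part of the Chern character. This uses Hankel determinants, as in the rationality criterion of Borel and Dwork \cite{Dwo60}, and the decay of binomial polynomials that underlies P\'olya's theorem on integer-valued entire functions \cite{Pol15}. Most primes of size about $n$ then split almost completely in the fields generated by the roots of the recurrence. To conclude that the roots are rational we use one recent result from outside geometry, the zero-free half-plane for Dedekind zeta functions of Cureton and Thorner \cite{CT26}. It is at present a preprint, and we state it as Theorem \ref{thm:CT}. Theorems \ref{intro:cells}--\ref{intro:cyclotomic} depend on it, and Theorem \ref{intro:hilbert} does not.

The number $n_0$ given by the proof is very large. We do not settle $(A_n)$ and $(B_n)$ for the finitely many remaining $n\equiv3\pmod4$, nor $(C_n)$ for odd $n$ or small index.

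\medskip

Section \ref{sec:hilbert} contains the proof of Theorem \ref{intro:hilbert}. In Section \ref{sec:series} we encode the Pontryagin classes in a linear functional and describe it twice, once by integers and once by the zeros of the Hilbert series. Section \ref{sec:rationality} compares the two descriptions. The hypothesis on the index enters in Section \ref{sec:cyclotomic}, where we prove Theorem \ref{intro:cyclotomic}. The applications to Fujita's conjectures are collected in Section \ref{sec:applications}.

\subsection*{Notation}
The following symbols keep their meaning from Section \ref{sec:series} on.
\begin{center}
\begin{tabular}{r|l}
$n$, $r$ & the dimension and the index of $M$\\
$z$, $s$ & $z=e^x$ and $s=z-2+z^{-1}$\\
$S(x)$ & $\sinh(x/2)/(x/2)$\\
$\eta$ & a fixed real number with $0<\eta\le 1/1000$\\
$E$, $J$, $N$ & $n^{1+\eta}$, $\lceil n^{1-\eta}\rceil$, $\lceil n^{3\eta}\rceil$\\
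$m$, $m'$ & $\lfloor n/2\rfloor$, $m-N$\\
$[x^k]F$ & the coefficient of $x^k$ in $F$\\
$\|\varphi\|$ & the sum of the absolute values of the coefficients of $\varphi$
\end{tabular}
\end{center}
\medskip

Whenever $\eta$ is involved, $n$ is taken sufficiently large in terms of $\eta$. All estimates written with $O(\cdot)$ or $o(\cdot)$ depend only on $\eta$, and never on $M$. In particular, $n^{O(J)}=e^{o(n)}$.

\section{An upper bound for Hilbert functions}\label{sec:hilbert}

The goal of this section is to bound $h^0(X,L^k)$ by the volume of a slightly larger multiple of $L$. We begin with an inequality in positive characteristic.

\subsection{Frobenius push-forwards}

Let $y$ be a closed point of a smooth variety over an algebraically closed field of characteristic $p$, and let $q$ be a power of $p$. We write $\fm_y^{[q]}$ for the ideal generated by the $q$-th powers of the elements of $\fm_y$. The ring $\cO_y/\fm_y^{[q]}$ is Artinian and Gorenstein. Its socle is thus one-dimensional and lies in every nonzero ideal.

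\begin{lemma}\label{lem:socle}
Let $Y$ be a smooth projective variety of dimension $n$ over an algebraically closed field of characteristic $p$, and let $G$ be a line bundle on $Y$. Suppose that, for every $y$ in a dense set of closed points, some global section of $G$ generates the socle of $G_y/\fm_y^{[q]}G_y$. Then every line bundle $G'$ satisfies
\[
q^n\,h^0(Y,G')\le h^0(Y,G\otimes G'^{\,q}).
\]
\end{lemma}

\begin{proof}
Let $\Fr$ be the absolute $q$-th power Frobenius. The sheaf $\Fr_*G$ is locally free of rank $q^n$, and we claim that its global sections span its generic fiber.

Otherwise there are an affine open set $U$ trivializing $G$ and a nonzero $\cO_U$-linear map $\ell\colon \Fr_*\cO_U\to\cO_U$ that kills all global sections of $G$. By duality for the finite map $\Fr$, the sheaf $\mathcal{H}om(\Fr_*\cO_U,\cO_U)$ is an invertible $\Fr_*\cO_U$-module. After shrinking $U$ it is generated by $\ell$, which means that the pairing $(a,b)\mapsto\ell(ab)$ is perfect. For each closed point $y\in U$, the induced pairing on $\cO_y/\fm_y^{[q]}$ is then perfect, so $\ell$ does not vanish on the socle. This contradicts the hypothesis.

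We obtain an injection $\cO_Y^{\oplus q^n}\to\Fr_*G$. Tensoring with $G'$ and using the projection formula gives the inequality.
\end{proof}

\subsection{Log canonical centers}

The sections required in Lemma \ref{lem:socle} will come from the following divisors. Recall that $t_n=n(\log\log n+2.34)$.

\begin{theorem}[{\cite[Theorems 4.1 and 5.1]{GL21}}]\label{thm:GL}
Let $L$ be an ample line bundle on a smooth complex projective variety $X$ of dimension $n\ge3$, and let $x\in X$. There is an effective $\Q$-divisor $\Delta\sim_\Q tL$ with $t\le t_n$ such that $(X,\Delta)$ is log canonical at $x$ and $\{x\}$ is a log canonical center.
\end{theorem}

We also use two facts on test ideals. For a fixed ideal $\mathfrak a$ and a fixed rational exponent $c$, the multiplier ideal $\mathcal J(\mathfrak a^c)$ reduces to the test ideal $\tau(\mathfrak a^c)$ over all closed points in a dense open subset of the base of a model \cite[Theorem 6.8]{HY03}. At a smooth point $y$ in characteristic $p$, we have $\tau(\mathfrak a^c)\subseteq\fm_y$ if and only if $\mathfrak a^{\lceil cq\rceil}\subseteq\fm_y^{[q]}$ for every power $q$ of $p$ \cite[Section 2]{BMS08}.

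\begin{theorem}\label{thm:hilbert}
For $X$ and $L$ as in Theorem \ref{thm:GL} and all $k\ge0$, we have
\[
h^0(X,L^k)\le \frac{(L^n)}{n!}\,(k+t_n)^n .
\]
\end{theorem}

\begin{proof}
Choose a finitely generated ring $R_0\subset\C$ and a smooth projective model $\mathcal X\to\Spec R_0$ of $X$, with geometrically integral fibers, to which $L$ extends as a relatively ample line bundle. Fix $e$ such that $L^e$ is relatively very ample. Choose $x\in X(\C)$ lying over the generic point of $\mathcal X$, and let $\Delta$ be given by Theorem \ref{thm:GL}. Write $\Delta=\frac1b\operatorname{div}(\xi)$, where $\xi\in H^0(X,L^a)$ and $a/b\le t_n$.

There is a divisorial valuation $v$ centered at $x$ whose log discrepancy $A$ with respect to $X$ equals $v(\Delta)$. For a rational number $0<\epsilon<1$, put $\lambda=(1-\epsilon)/b$ and $\kappa=\epsilon A$. The ideal $\mathcal J(\xi^\lambda)$ is trivial at $x$. Since $\lambda v(\xi)+\kappa v(\fm_x)\ge A$, we have $\mathcal J(\xi^\lambda\fm_x^\kappa)\subseteq\fm_x$. We regard $\xi^\lambda\fm_x^\kappa$ as $(\xi^{l\lambda}\fm_x^{l\kappa})^{1/l}$, where $l$ is a common denominator of $\lambda$ and $\kappa$.

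Spread out $x$ and $\xi$ over a finitely generated ring $R$ with $R_0\subseteq R\subset\C$, localized so that both multiplier ideals reduce to test ideals at all closed points. By the choice of $x$, the morphism $\Spec R\to\mathcal X$ is dominant, so its image contains a dense open set. Let $Y$ be a geometric fiber of $\mathcal X$, over a closed point of $\Spec R_0$, that meets this open set, and let $p$ be its characteristic. For every closed point $y$ in a dense open subset of $Y$ we obtain a section $\xi_y\in H^0(Y,L^a)$ vanishing at $y$, with
\[
\tau(\xi_y^\lambda)\not\subseteq\fm_y
\qquad\text{and}\qquad
\tau(\xi_y^\lambda\fm_y^\kappa)\subseteq\fm_y .
\]

The first condition gives $\xi_y^{\lceil\lambda q\rceil}\notin\fm_y^{[q]}$ for all large $q$. Hence $\xi_y^{\lfloor\lambda q\rfloor}\notin\fm_y^{[q]}$ for every $q$, since a containment would persist under $p$-th powers. The second condition, together with $\xi_y\in\fm_y$, gives
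\[
\xi_y^{\lfloor\lambda q\rfloor}\fm_y^{\,l_q}\subseteq\fm_y^{[q]},
\qquad\text{where}\quad
l_q=(\lambda+\kappa)\,l\lceil q/l\rceil-\lfloor\lambda q\rfloor .
\]
The number $l_q$ does not depend on $y$, and $l_q/q\to\kappa$.

The socle of $\cO_y/\fm_y^{[q]}$ is therefore generated by $\xi_y^{\lfloor\lambda q\rfloor}w$ for some $w\in\cO_y$, and only the class of $w$ modulo $\fm_y^{l_q}$ matters. Every such class is represented by a global section of $L^{el_q}$. So Lemma \ref{lem:socle} applies to $G=L^{a\lfloor\lambda q\rfloor+el_q}$. By semicontinuity,
\[
h^0(X,L^k)\le h^0(Y,L^k)\le q^{-n}h^0\bigl(Y,L^{kq+a\lfloor\lambda q\rfloor+el_q}\bigr).
\]
As $q\to\infty$, the right side tends to $(L^n)(k+a\lambda+e\kappa)^n/n!$. Neither $e$ nor $A$ depends on $\epsilon$, so we conclude by letting $\epsilon\to0$.
\end{proof}

\begin{remark}
The proof uses nothing about $t_n$ beyond Theorem \ref{thm:GL}. Han \cite{Han26} has constructed such divisors with $t=O(n)$, which improves the shift accordingly. For what follows, any bound of the form $n^{1+o(1)}$ is enough.
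\end{remark}

\section{Hilbert series of Fano cohomology projective spaces}\label{sec:series}

We now turn to the manifolds that appear in $(C_n)$.

\begin{definition}
A \emph{Fano cohomology projective space} is a Fano $n$-fold $M$ with $H^*(M,\Z)\cong\Z[x]/(x^{n+1})$, where $x$ has degree $2$.
\end{definition}

Fix such a manifold. We take $x=c_1(L)$ with $L$ ample, so that $(L^n)=1$, and we write $c_1(M)=rx$. Let $P(k)=\chi(M,L^k)$. Kodaira vanishing gives $P(k)=h^0(M,L^k)$ for $k>-r$, and Serre duality gives $P(-r-k)=(-1)^nP(k)$. Consequently
\[
\sum_{k\ge0}h^0(M,L^k)z^k=\frac{h(z)}{(1-z)^{n+1}},
\]
where $h\in\Z[z]$ is palindromic of degree $n+1-r$ and $h(0)=h(1)=1$. Since $h(1)$ is odd, the degree is an even number $2g$. Thus
\[
z^{-g}h(z)=f(s)
\]
for a monic polynomial $f\in\Z[s]$ of degree $g=(n+1-r)/2$ with $f(0)=1$. Through $s=4\sinh^2(x/2)$ we also regard $f$ as an even entire function of $x$, denoted $F(x)$. By the theorem of Kobayashi and Ochiai \cite{KO73}, $M\cong\p^n$ if and only if $g=0$.

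\subsection{The Riemann--Roch functional}

The function $F$ measures how far the $\hat A$-class of $M$ is from that of $\p^n$.

\begin{proposition}\label{prop:RR}
There are integers $\omega_1,\dots,\omega_n$ such that
\[
F(x)\equiv S(x)^{n+1}\hat A(M)\equiv\prod_{a=1}^nS(ax)^{\omega_a}\pmod{x^{n+1}}.
\]
\end{proposition}

\begin{proof}
Write $h(z)=\sum_jh_jz^j$. Riemann--Roch on $\p^n$ gives
\[
P(k)=\sum_jh_j\binom{k-j+n}{n}=[x^n]\,e^{(k+r/2)x}F(x)S(x)^{-n-1},
\]
and Riemann--Roch on $M$ gives $P(k)=[x^n]\,e^{(k+r/2)x}\hat A(M)$. These hold for all $k$, which proves the first congruence.

The Atiyah--Hirzebruch spectral sequence of $M$ degenerates, and $(L-1)^j$ has leading term $x^j$. Hence $1,L,\dots,L^n$ is a $\Z$-basis of the topological $K$-group of $M$. Expand the tangent bundle in this basis. The second congruence follows because $\hat A$ is multiplicative and $\hat A(L^a)=S(ax)^{-1}$.
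\end{proof}

\begin{example}\label{ex:sextic}
A smooth sextic in the weighted projective space $\p(1^n,2,3)$ has degree one and $h(z)=1-z+z^2$. Here
\[
F(x)=1+s=\frac{S(x)S(6x)}{S(2x)S(3x)}.
\]
This manifold fails to be a cohomology projective space because of its middle cohomology. Proposition \ref{prop:RR} does not see that failure, which is why we will need the signature in Section \ref{sec:applications}.
\end{example}

\begin{definition}
Let $V$ be the space of polynomials $\varphi\in\C[y]$ with $\varphi(0)=0$ and $\deg\varphi\le m$. The \emph{Riemann--Roch functional} of $M$ is
\[
\Lambda\colon V\to\C,\qquad \Lambda(\varphi)=\sum_{a=1}^n\omega_a\varphi(a^2).
\]
We call $\varphi\in\Q[y]$ \emph{integral} if $\varphi(a^2)\in\Z$ for all $a\in\Z$.
\end{definition}

By construction, $\Lambda$ takes integer values on the integral elements of $V$. For a second description of $\Lambda$, let $\pm2\pi i/\alpha_j$ be the zeros of $F$, counted with multiplicity and ordered so that $|\alpha_1|\ge|\alpha_2|\ge\cdots$. Since $F$ is even and of exponential type, Hadamard's theorem gives
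\[
F(x)=\prod_j\Bigl(1+\frac{\alpha_j^2x^2}{4\pi^2}\Bigr),
\qquad\text{while}\qquad
S(ax)=\prod_{l\ge1}\Bigl(1+\frac{(a/l)^2x^2}{4\pi^2}\Bigr).
\]
Taking logarithms in Proposition \ref{prop:RR}, we find
\begin{equation}\label{eq:moments}
\sum_j\alpha_j^{2k}=\zeta(2k)\,\Lambda(y^k)\qquad(1\le k\le m).
\end{equation}
We index the pairs $(j,d)$ with $d\ge1$ by a single letter $i$, and put $\beta_i=\alpha_j/d$ and $\epsilon_i=\mu(d)$, where $\mu$ is the M\"obius function. Since $\zeta(2k)^{-1}=\sum_d\mu(d)d^{-2k}$, equation \eqref{eq:moments} becomes
\begin{equation}\label{eq:analytic}
\Lambda(\varphi)=\sum_i\epsilon_i\,\varphi(\beta_i^2)\qquad(\varphi\in V).
\end{equation}

\subsection{Zeros near the origin}

Theorem \ref{thm:hilbert} implies that few of the $\alpha_j$ are large.

\begin{proposition}\label{prop:zeros}
We have $|\alpha_j|\le E/j$ for all $j$.
\end{proposition}

\begin{proof}
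For real $x>0$, comparison with an integral gives
\[
\sum_{k\ge0}\frac{(k+t_n)^n}{n!}e^{-kx}\le e^{(t_n+1)x}\int_0^\infty\frac{t^n}{n!}e^{-tx}\,dt=\frac{e^{(t_n+1)x}}{x^{n+1}}.
\]
As $1-e^{-x}\le x$, Theorem \ref{thm:hilbert} yields $0<h(z)\le z^{-t_n-1}$ for $0<z\le1$. Since $h$ is palindromic of degree at most $n$, we also have $0<h(z)\le z^{n+t_n+1}$ for $z\ge1$. For real $w<-1/2$, Chebyshev's inequality for the growth of a polynomial outside the interval $[1/2,1]$ gives $|h(1+w)|\le2^{t_n+1}(8|w|)^n$. Put $\gamma=(1+\eta/2)^{-1}$. Since $t_n\ge n$, the three estimates together show that
\begin{equation}\label{eq:growth}
\log|h(1+w)|\le C\,t_n|w|^\gamma
\end{equation}
for all real $w$, where $C$ depends only on $\eta$.

On the upper half-plane, $\re((-iw)^\gamma)$ is harmonic and lies between $\cos(\gamma\pi/2)|w|^\gamma$ and $|w|^\gamma$. It dominates $\log|h(1+w)|$ at infinity. By the maximum principle and complex conjugation, \eqref{eq:growth} thus holds for all $w\in\C$ after enlarging $C$.

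Since $h(1)=1$, Jensen's formula bounds the number of zeros of $h$ in $|z-1|\le\rho$ by $(E_0\rho)^\gamma$, where $E_0=O(t_n^{1/\gamma})$. This number is an integer, so it vanishes when $E_0\rho<1$. It is therefore at most $E_0\rho$ for every $\rho>0$.

On the disc $|x|\le1$, the map $x\mapsto e^x$ is injective and $|e^x-1|\le2|x|$. So for $\rho\le1$ the function $F$ has at most $2E_0\rho$ zeros in $|x|\le\rho$. For $\rho\ge1$ it has at most $n(1+\rho/\pi)\le2n\rho$ such zeros. Taking $\rho=2\pi/|\alpha_j|$ gives $j|\alpha_j|=O(t_n^{1+\eta/2})$, which is at most $E$.
\end{proof}

It follows that $|\beta_i|\le E$ for all $i$, and that for every finite nonempty set $I$ of indices,
\begin{equation}\label{eq:sums}
\sum_i|\beta_i|^2\le\zeta(2)^2E^2\le3E^2,
\qquad
\sum_{i\in I}|\beta_i|\le E\,(1+\log|I|)^2 .
\end{equation}
By \eqref{eq:analytic} we also get
\begin{equation}\label{eq:size}
|\Lambda(\varphi)|\le3\,\|\varphi\|\,E^{2\deg\varphi}\qquad(\varphi\in V).
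\end{equation}

\section{Rationality of the Riemann--Roch functional}\label{sec:rationality}

Proposition \ref{prop:RR} gives no control over the exponents $\omega_a$. Here we replace them, at the cost of a slightly weaker congruence, by a sparse family of exponents with a positivity property. The index of $M$ plays no role in this section.

\subsection{A linear recurrence}

For $j\ge1$ let
\[
B_j(y)=\frac{2}{(2j)!}\prod_{l=0}^{j-1}(y-l^2).
\]
This polynomial is integral, because $B_j(a^2)=\binom{a+j}{2j}+\binom{a+j-1}{2j}$. It vanishes at $a^2$ for $0\le a<j$, and $B_j(j^2)=1$. For $j\ge2$ and $\beta\in\C$ we have
\begin{equation}\label{eq:decay}
|B_j(\beta^2)|\le\frac{2|\beta|^2}{j^2\binom{2j}{j}}\prod_{l\ge1}\Bigl(1+\frac{|\beta|^2}{l^2}\Bigr)\le2^{-j}|\beta|^2e^{\pi|\beta|}.
\end{equation}
In particular, $\|B_J\|=|B_J(-1)|\le1$.

\begin{definition}
A nonzero polynomial $R\in V$ \emph{annihilates} $\Lambda$ if $\Lambda$ vanishes on all multiples of $R$ of degree at most $m'$.
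\end{definition}

\begin{lemma}\label{lem:hankel}
There is a nonzero $Q\in\Z[y]$ of degree less than $N$ such that $B_JQ$ annihilates $\Lambda$.
\end{lemma}

\begin{proof}
Consider the integer matrix with entries $\Lambda(y^kB_j)$, where $0\le k<N$ and $J\le j\le m'$. By \eqref{eq:analytic} and multilinearity, its minor on the columns $j_1,\dots,j_N$ is
\[
\sum_{i_1,\dots,i_N}\ \prod_{l=1}^N\epsilon_{i_l}B_{j_l}(\beta_{i_l}^2)\prod_{l<l'}\bigl(\beta_{i_{l'}}^2-\beta_{i_l}^2\bigr).
\]
Only tuples of distinct indices contribute. By \eqref{eq:sums} and \eqref{eq:decay}, the absolute value of the minor is at most
\[
2^{-JN}\exp\bigl(\pi E(1+\log N)^2\bigr)\,(3E^2)^N(2E^2)^{N^2}.
\]
This is less than $1$, since $JN\ge n^{1+2\eta}$. So all maximal minors vanish, and a relation among the rows gives $Q$ with $\Lambda(QB_j)=0$ for $J\le j\le m'$. These $B_j$ span the multiples of $B_J$ of degree at most $m'$.
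\end{proof}

Fix such a $Q$ of the smallest possible degree. For a monic polynomial of a given degree, the property in Lemma \ref{lem:hankel} is a system of linear equations in its coefficients. By \eqref{eq:size}, the entries of this system are integers of absolute value at most $3E^n$. By Cramer's rule we may thus choose $Q$ primitive with $\log\|Q\|=O(Nn\log n)$. The next lemma improves this bound considerably. We write $\hgt$ for the absolute logarithmic Weil height, and refer to \cite[Chapter 1]{BG06} for its relation to the Mahler measure.

\begin{lemma}\label{lem:height}
We have $\log\|Q\|=O(N^2\log n)$. Moreover, for each root $y_0$ of $Q$ there is a nonzero $\delta\in\Q(y_0)$ with the following properties.
\begin{enumerate}
\item For every integral $\varphi$ of degree at most $n/3$, the number $\delta\varphi(y_0)$ is an algebraic integer.
\item For $0\le k\le n/3$, all conjugates of $\delta y_0^k$ have absolute value at most $e^{o(n)}E^{2k}$.
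\end{enumerate}
\end{lemma}

\begin{proof}
Put $Q_0=Q/(y-y_0)$ and $\delta=\Lambda(B_JQ_0)$. The polynomial $B_JQ_0\cdot(\varphi-\varphi(y_0))$ is a multiple of $B_JQ$, so
\begin{equation}\label{eq:isolate}
\Lambda(B_JQ_0\varphi)=\delta\,\varphi(y_0)\qquad\text{whenever }\deg(B_JQ_0\varphi)\le m'.
\end{equation}
If $\delta=0$, then $B_JQ_0$ annihilates $\Lambda$. The linear system in degree $\deg Q-1$ then has a complex solution, hence a rational one, contrary to the choice of $Q$. So $\delta\ne0$. By Gauss's lemma the coefficients of $Q_0$ are algebraic integers, and (1) follows from \eqref{eq:isolate}.

Every conjugate of $Q_0$ has Mahler measure at most that of $Q$, hence norm at most $2^N\|Q\|$. By \eqref{eq:size} and \eqref{eq:isolate}, for $0\le k\le n/3$ the conjugates of $\delta y_0^k$ are bounded by
\begin{equation}\label{eq:conjugates}
3\cdot2^N\|Q\|\,E^{2(J+N+k)}.
\end{equation}
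Take $k=\lfloor n/3\rfloor$. Then $y_0^k$ is a quotient of two algebraic integers whose conjugates are bounded by \eqref{eq:conjugates}. Hence $k\hgt(y_0)=O(Nn\log n)$, that is, $\hgt(y_0)=O(N\log n)$. Since $Q$ is primitive, the logarithm of its Mahler measure is the sum of the heights of its roots. This gives $\log\|Q\|=O(N^2\log n)$, and substituting into \eqref{eq:conjugates} proves (2).
\end{proof}

\subsection{Split primes}

To show that the roots of $Q$ are rational, we count prime ideals in the fields they generate. This rests on the following theorem, which extends the result of OpenAI \cite{OAI26} for Dirichlet $L$-functions. See \cite{Liu26} for further work on it, and \cite[Section 3.1]{CGHN26} for a discussion of its formalization.

\begin{theorem}[{Cureton--Thorner \cite[Theorem 1.1]{CT26}}]\label{thm:CT}
For every number field $K$, the Dedekind zeta function $\zeta_K$ has no zeros of real part greater than $31/32$.
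\end{theorem}

We only need the smoothed prime ideal theorem below; a full Chebotarev theorem is derived in \cite{FSW26}. Fix a smooth function $W\ge0$ supported in $[1/4,1/2]$ with $\int W=1$. Let $n_K$ be the degree of $K$ and $d_K$ the absolute value of its discriminant.

\begin{lemma}\label{lem:primes}
Uniformly over all number fields $K$,
\[
\sum_{\fp}\sum_{k\ge1}W\Bigl(\frac{\Nm\fp^k}{n}\Bigr)\log\Nm\fp=n+O\bigl(n^{63/64}(n_K+\log d_K)\bigr).
\]
\end{lemma}

\begin{proof}
By Mellin inversion, the left side is
\[
-\frac1{2\pi i}\int_{\re w=2}\frac{\zeta_K'}{\zeta_K}(w)\,\widetilde W(w)\,n^w\,dw,
\]
where the Mellin transform $\widetilde W$ decays rapidly in vertical strips and $\widetilde W(1)=1$. Move the contour to $\re w=63/64$. By Theorem \ref{thm:CT}, we cross only the pole at $w=1$, and the new line stays at distance at least $1/64$ from all zeros. The local partial fraction expansion \cite[Proposition 5.7]{IK04} then bounds $\zeta_K'/\zeta_K$ on that line by $O(\log d_K+n_K\log(|w|+2))$.
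\end{proof}

The primes enter through the polynomials
\[
\varphi_p(y)=\frac{y^{(p+1)/2}-y}{p}\qquad(p\text{ an odd prime}).
\]
They are integral by Fermat's little theorem, and $\deg\varphi_p\le n/3$ for $p\le n/2$.

\begin{proposition}\label{prop:roots}
Every root of $Q$ has the form $a^2$ for an integer $a$ with $0\le a\le2E$.
\end{proposition}

\begin{proof}
Let $y_0=a^2$ be a root, let $\delta$ be as in Lemma \ref{lem:height}, and put $K=\Q(a)$, so that $n_K\le2N$. Let $c$ be the leading coefficient of $Q$. Then $ca$ is an algebraic integer with conjugates bounded by $\exp(O(N^2\log n))$. Let $b$ be the absolute value of the product of $c$ and the discriminant of the order $\Z[ca]$. We have
\[
\log d_K\le\log b=O(N^4\log n)=O(n^{12\eta}\log n).
\]

Let $p\le n/2$ be an odd prime not dividing $b$. It is unramified in $K$, and $a$ generates the residue field at every prime $\fp$ above $p$. By Lemma \ref{lem:height}(1), the number $\delta\,a(a^p-a)/p$ is an algebraic integer. If $\fp\nmid\delta$, the residue of $a$ therefore lies in $\mathbb F_p$, and $\Nm\fp=p$. It follows that at least $n_K-v_p(\Nm\delta)$ prime ideals have norm $p$.

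By Lemma \ref{lem:height}(2) we have $\log|\Nm\delta|\le n_K\cdot o(n)$. The left side of Lemma \ref{lem:primes} is thus at least
\[
n_K\sum_pW(p/n)\log p-O\bigl(n_K\log b+\log|\Nm\delta|\bigr)=n_K\,(1-o(1))\,n,
\]
by the prime number theorem. The right side is $(1+o(1))n$, because $12\eta<1/64$. Hence $n_K=1$ and $a\in\Q$.

Now $\delta$ is a nonzero integer of size $e^{o(n)}$, and $\delta a^{2k}\in\Z$ for $k=\lfloor n/3\rfloor$. This forces $a\in\Z$. Finally, $|a|^{2k}\le e^{o(n)}E^{2k}$ by Lemma \ref{lem:height}(2), so $|a|\le2E$.
\end{proof}

The same polynomials rule out multiple roots.

\begin{proposition}\label{prop:atoms}
There are a set $\cA$ of at most $2J$ integers in $[1,2E]$ and nonzero rational numbers $\nu_a$, with numerators and denominators of size $e^{o(n)}$, such that
\[
\Lambda(\varphi)=\sum_{a\in\cA}\nu_a\,\varphi(a^2)\qquad\text{for all $\varphi\in V$ of degree at most $m'$.}
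\]
\end{proposition}

\begin{proof}
Among the monic divisors of $B_JQ$ that lie in $V$ and annihilate $\Lambda$, let $R$ have the smallest degree. Then $\deg R\le2J$, and the roots of $R$ are squares of integers in $[0,2E]$. For each root $a^2$ of $R$, put $R_a=R/(y-a^2)$. When $R_a\in V$, the integer $\Lambda(R_a)$ has size $e^{o(n)}$ by \eqref{eq:size}, and as in \eqref{eq:isolate},
\begin{equation}\label{eq:isolate2}
\Lambda(R_a\psi)=\Lambda(R_a)\,\psi(a^2)\qquad\text{whenever }\deg(R_a\psi)\le m'.
\end{equation}

Suppose that $a^2$ is a multiple root. Then $R_a\in V$, and $\Lambda(R_a)\ne0$ by \eqref{eq:isolate2} and minimality. For an odd prime $p\le n/2$, take $\psi=(\varphi_p-\varphi_p(a^2))/(y-a^2)$. The polynomial $R_a\psi$ is integral, being the product of $R/(y-a^2)^2\in\Z[y]$ and $\varphi_p-\varphi_p(a^2)$. On the other hand,
\[
p\,\psi(a^2)=p\,\varphi_p'(a^2)=\tfrac{p+1}{2}\,a^{p-1}-1
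\]
is an integer prime to $p$. So \eqref{eq:isolate2} shows that $p$ divides $\Lambda(R_a)$. The product of these primes is $e^{(1/2+o(1))n}$, a contradiction.

Thus $R$ is squarefree. By Lagrange interpolation, the formula holds with $\nu_a=\Lambda(R_a)/R_a(a^2)$, where $a^2$ runs over the nonzero roots of $R$. We discard those $a$ for which $\nu_a=0$.
\end{proof}

\subsection{Positivity of multiplicities}

We now have two atomic measures, given by \eqref{eq:analytic} and Proposition \ref{prop:atoms}, whose first $m'$ moments agree. The next lemma shows that their masses agree locally, away from the origin. Put $Y=n^{4\eta}$.

\begin{lemma}\label{lem:local}
Let $y_i$ and $w_i$ be countably many complex numbers such that
\[
|y_i|\le n^3,\qquad\sum_i|w_iy_i|\le e^{o(n)},\qquad\sum_iw_iy_i^k=0\quad(1\le k\le m').
\]
Suppose that the $y_i$ take at most $n^{1-\eta/2}$ distinct values of modulus greater than $Y$. Then for every $y_*$ with $4Y\le|y_*|\le n^3$ there is a radius $\rho\in[n^{-2},2n^{-2}]$ such that
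\[
\Bigl|\sum_{|y_i-y_*|<\rho}w_i\Bigr|\le e^{-n/10}.
\]
\end{lemma}

\begin{proof}
Let $Z$ be the set of values of modulus greater than $Y$, and put
\[
G(y)=\sum_i\frac{w_iy_i}{y-y_i},\qquad \Pi(y)=\prod_{y'\in Z}\Bigl(1-\frac{y'}{y}\Bigr).
\]
The product $\Pi G$ is holomorphic for $|y|>Y$ and vanishes to order greater than $m'$ at infinity. On the circle $|y|=2Y$ it is bounded by $(2n^3)^{|Z|}e^{o(n)}=e^{o(n)}$. By the Schwarz lemma, $|\Pi G|\le e^{o(n)}(2/3)^{m'}$ for $|y|\ge3Y$.

Choose $\rho\in[n^{-2},2n^{-2}]$ so that the circle $|y-y_*|=\rho$ has distance at least $n^{-3}$ from $Z$. On this circle $|\Pi|\ge(2n^6)^{-|Z|}=e^{-o(n)}$, and so $|G|\le e^{-n/10}$. The sum in the statement is the integral of $G(y)\,dy/(2\pi iy)$ over this circle.
\end{proof}

For $d\ge1$ we put
\[
e_d=\sum_{a\in\cA,\ d\mid a}\nu_a .
\]

\begin{theorem}\label{thm:structure}
The numbers $\nu_a$ are integers, $e_d\ge0$ for all $d\ge2n^{2\eta}$, and
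\[
F(x)\equiv\prod_{a\in\cA}S(ax)^{\nu_a}\pmod{x^{2m'+2}}.
\]
\end{theorem}

\begin{proof}
The congruence follows by taking logarithms and using \eqref{eq:moments} and Proposition \ref{prop:atoms}.

Apply Lemma \ref{lem:local} to the points $\beta_i^2$ with weights $\epsilon_i$ and the points $a^2$ with weights $-\nu_a$. By Proposition \ref{prop:zeros}, only $O(n^{1-\eta}\log n)$ of these have modulus greater than $Y$. For $a\in\cA$ with $a\ge2n^{2\eta}$, we find that $\nu_a$ is within $e^{-n/10}$ of the integer $\sum\epsilon_i$, the sum being over the $\beta_i^2$ in a disc of radius at most $2n^{-2}$ around $a^2$. The denominator of $\nu_a$ is $e^{o(n)}$, so $\nu_a$ equals this integer. For smaller $a$, we get $\nu_a\in\Z$ by descending induction from
\[
\Lambda(B_a)=\nu_a+\sum_{a'\in\cA,\ a'>a}\nu_{a'}B_a(a'^2).
\]

Since $\nu_a\ne0$, each of the discs above contains some $\beta_i^2$, and then $a\le2|\beta_i|$. The discs are disjoint, so \eqref{eq:sums} gives $\sum_{a\in\cA}a=O(E\log^2n)$. Hence there are only $O(n^{1-\eta}\log^2n)$ pairs $(a,l)$ with $a\in\cA$, $l\ge1$ and $(a/l)^2>Y$.

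We can therefore apply Lemma \ref{lem:local} again, to the points $\alpha_j^2$ with weights $1$ and the points $(a/l)^2$ with weights $-\nu_a$. The moments vanish by \eqref{eq:moments}. Take $y_*=d^2$ with $2n^{2\eta}\le d\le2E$. If $a/l\ge1$ and $a/l\ne d$, then $l\le2E$, and so $|(a/l)^2-d^2|\ge1/E>2n^{-2}$. The points $(a/l)^2$ in the disc thus have total weight exactly $-e_d$. It follows that the integer $e_d$ is the number of $\alpha_j^2$ in the disc, which is nonnegative. For $d>2E$ we have $e_d=0$.
\end{proof}

\section{Cyclotomic Hilbert series}\label{sec:cyclotomic}

Let $u=\prod_{a\in\cA}S(ax)^{\nu_a}$, regarded as an element of $\Q[[x^2]]=\Q[[s]]$. Theorem \ref{thm:structure} says that
\begin{equation}\label{eq:congruence}
f\equiv u\pmod{s^{m'+1}}.
\end{equation}
When the index is large, $\deg f$ is much smaller than $m'$, so the Taylor series of $u$ has a long gap. We show in this section that such a gap forces $f=u$.

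\subsection{Zeros and poles of the approximation}

For a root of unity $\zeta\ne1$, put $\sigma_\zeta=2-\zeta-\zeta^{-1}\in(0,4]$.

\begin{lemma}\label{lem:rational}
The series $u$ is a rational function of $s$. Its zeros and poles in $\C$ lie in the interval $(-4,0)$, and there are at most $4n^{4\eta}$ distinct poles.
\end{lemma}

\begin{proof}
We have $S(x)^2=s/x^2$ and
\[
U_a(s):=\frac{S(ax)^2}{S(x)^2}=\frac{z^a-2+z^{-a}}{a^2s}=\prod_{\zeta^a=1,\ \zeta\ne1}\Bigl(1+\frac{s}{\sigma_\zeta}\Bigr)\in1+a^{-2}s\,\Z[s].
\]
Therefore
\begin{equation}\label{eq:square}
u^2=\Bigl(\frac{s}{x^2}\Bigr)^{e_1}\prod_{a\in\cA}U_a^{\nu_a}
=\Bigl(\frac{s}{x^2}\Bigr)^{e_1}\prod_{\zeta\ne1}\Bigl(1+\frac{s}{\sigma_\zeta}\Bigr)^{e_{\operatorname{ord}\zeta}}.
\end{equation}

We first show that $e_1=0$. Let $p\le n/2$ be an odd prime dividing no element of $\cA$. By \eqref{eq:congruence} and \eqref{eq:square}, the coefficients of $(x^2/s)^{e_1}$ are $p$-integral up to degree $m'$. In the classical expansion
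\[
\frac{x^2}{s}=\sum_{k\ge0}(-1)^k\frac{2\,(k!)^2}{(2k+2)!}\,s^k,
\]
the coefficients with $k<(p-1)/2$ are $p$-integral, and the next one has valuation $-1$. Hence $p\mid e_1$. So every odd prime $p\le n/2$ divides $e_1\prod_{a\in\cA}a$. This integer has size $e^{o(n)}$, and must be zero.

Next we show that $e_2=0$. The logarithmic derivative of $f^2$ has integer coefficients, so \eqref{eq:congruence} and \eqref{eq:square} give
\[
\sum_{\zeta\ne1}e_{\operatorname{ord}\zeta}\,\sigma_\zeta^{-m'}\in\Z .
\]
Extend the $2$-adic valuation to $\overline\Q$. We have $\sigma_{-1}=4$, whereas $\sigma_\zeta=(1-\zeta)(1-\zeta^{-1})$ has valuation at most $1$ for $\zeta\ne\pm1$. Thus $2^{m'}$ divides $e_2$, and $|e_2|\le e^{o(n)}$ forces $e_2=0$.

The remaining factors in \eqref{eq:square} come in equal pairs indexed by $\zeta$ and $\zeta^{-1}$. So $u$ is rational, with zeros and poles in $(-4,0)$. By Theorem \ref{thm:structure}, the poles come from roots of unity of order less than $2n^{2\eta}$.
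\end{proof}

\subsection{Gaps in Taylor series}

It is classical that a real-rooted polynomial has no two consecutive vanishing coefficients between nonzero ones. We need an extension to rational functions that does not depend on the orders of the poles.

\begin{lemma}\label{lem:gap}
Let $f\in\R[s]$ have degree $g$. Let $u\in\R(s)$ have only real zeros and poles in $\C$, with at most $\ell$ distinct poles, and assume that $f(0)=u(0)=1$. If $u\ne f$, then $u-f$ vanishes at $s=0$ to order at most $g+2\ell+4$.
\end{lemma}

\begin{proof}
Let $k$ be the order of vanishing, and consider the nonconstant map $\phi=f/u\colon\p^1\to\p^1$. Its poles lie on the circle $\R\cup\{\infty\}$. There are $\deg\phi$ paths $\gamma\colon[0,1]\to\p^1$ with $\phi(\gamma(t))=1-t$ that together list each fiber over $[0,1]$ with multiplicity. To construct them, lift the intervals between consecutive critical values and concatenate the lifts.

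Exactly $k$ of these paths start at $s=0$. In a local coordinate $w$ with real Taylor coefficients we have $\phi=1\pm w^k$. The $k$ paths therefore leave the origin along $k$ distinct rays, which alternate with $k$ rays on which $\phi>1$. At most two of the paths leave along the real axis.

We claim that two paths $\gamma_1,\gamma_2$ leaving into the upper half-plane cannot have the same endpoint. Suppose that they do. Take a ray between them on which $\phi>1$, and continue it to a lift $\gamma_3$ of $[1,\infty]$. Replace the parts of all three paths in the lower half-plane by their complex conjugates. Since $\phi$ is real, the values of $\phi$ along the paths do not change. Now identify the closed upper half-plane, together with $\infty$, with the closed unit disc.

The paths $\gamma_1$ and $\gamma_2$ form a loop in the closed disc, which near the starting point consists of just the two rays. Its winding number is $0$ outside the disc, and hence $\pm1$ in the sector between the two rays. Apart from its starting point, $\gamma_3$ misses the loop, since $\phi>1$ on it. It begins in that sector, so the winding number at its endpoint is $\pm1$. But this endpoint is a pole of $\phi$ and lies on the boundary of the disc, where the winding number is $0$. This proves the claim, and the same holds for the lower half-plane.

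Consequently, of the paths that do not leave along the real axis, at most $2(\ell+1)$ end at a pole of $u$ or at $\infty$. At any other point, $\phi$ vanishes to at most the same order as $f$, so at most $g$ paths end at such points. Altogether, $k\le2+2(\ell+1)+g$.
\end{proof}

\begin{theorem}\label{thm:cyclotomic}
Let $\varepsilon>0$, and let $M$ be a Fano cohomology projective space of dimension $n$ and index $r\ge n^\varepsilon$. If $n$ is sufficiently large in terms of $\varepsilon$, then all roots of $f$ lie in $(-4,0)$, and $h$ is a product of cyclotomic polynomials.
\end{theorem}

\begin{proof}
Take $\eta=\min(\varepsilon/5,1/1000)$. If $f\ne u$, then \eqref{eq:congruence} and Lemmas \ref{lem:rational} and \ref{lem:gap} give
\[
\frac{n+1}{2}-N\le m'+1\le\frac{n+1-r}{2}+8n^{4\eta}+4 .
\]
Thus $r\le2N+16n^{4\eta}+8<n^{5\eta}$, contrary to the hypothesis. So $f=u$. The roots of $f$ are then of the form $-\sigma_\zeta$ with $\zeta\ne\pm1$, and the roots of the monic integer polynomial $h$ are roots of unity.
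\end{proof}

\begin{example}\label{ex:index-one}
Proposition \ref{prop:RR} can hold for a non-cyclotomic $h$ when the index is small. Let $4\mid n$ and $f=1-s+s^2-\dots+s^m$. This is a monic polynomial of the degree required for $r=1$, and it has no real roots. By Example \ref{ex:sextic}, it is congruent to $S(2x)S(3x)/(S(x)S(6x))$ modulo $x^{n+1}$.
\end{example}

\section{Applications to Fujita's conjectures}\label{sec:applications}

\subsection{The signature}

By Proposition \ref{prop:RR}, the polynomial $f$ determines the Pontryagin classes of $M$, and hence its signature. When the roots of $f$ lie in $(-4,0)$, the resulting formula has no cancellation.

\begin{proposition}\label{prop:signature}
Let $M$ be a Fano cohomology projective space of dimension $n=2m$. If all roots of $f$ lie in $(-4,0)$, then $M\cong\p^n$.
\end{proposition}

\begin{proof}
We have $(x/2)\coth(x/2)=S(2x)/S(x)^2$. The signature theorem and Proposition \ref{prop:RR} therefore give
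\[
\sign(M)=\frac12\operatorname*{Res}_{x=0}\ \coth^{n+1}\Bigl(\frac x2\Bigr)\frac{F(x)^2}{F(2x)}\,dx .
\]
Write $f=\prod_{j=1}^g\bigl(1+(1+\kappa_j)s/4\bigr)$ with $\kappa_j>0$, and substitute $t=\tanh(x/2)$. Then $dx=2\,dt/(1-t^2)$, and the $j$-th factors of $F(x)$ and $F(2x)$ become
\[
\frac{1+\kappa_jt^2}{1-t^2}
\qquad\text{and}\qquad
\frac{1+(2+4\kappa_j)t^2+t^4}{(1-t^2)^2}.
\]
With $v=-t^2$ we obtain
\begin{equation}\label{eq:signature}
(-1)^m\sign(M)=[v^m]\,\frac1{1+v}\prod_{j=1}^gG_{\kappa_j}(v),
\qquad
G_\kappa(v)=\frac{(1-\kappa v)^2}{1-(2+4\kappa)v+v^2}.
\end{equation}

The denominator of $G_\kappa$ is $(1-\lambda v)(1-v/\lambda)$, where $\lambda>1+4\kappa$. The coefficients of
\[
\frac{(1-\kappa v)^2}{1-\lambda v}=1+(\lambda-2\kappa)v+(\lambda-\kappa)^2\sum_{k\ge2}\lambda^{k-2}v^k
\]
are strictly increasing. Hence both $G_\kappa$ and $(1-v)G_\kappa$ have positive coefficients, and the latter begins with $1+(1+2\kappa)v$. It follows that every nonconstant coefficient of
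\[
\frac{G_\kappa(v)}{1+v}=\frac{(1-v)G_\kappa(v)}{1-v^2}
\]
is greater than $1$. Multiplying by further factors $G_{\kappa_j}$ can only increase the coefficients. So if $g\ge1$, the right side of \eqref{eq:signature} exceeds $1$. But $H^n(M,\Z)$ has rank one, so $|\sign(M)|=1$. We conclude that $g=0$, and $M\cong\p^n$ by \cite{KO73}.
\end{proof}

\begin{example}
For $n=2$, the sextic of Example \ref{ex:sextic} is a del Pezzo surface of degree one. Here $g=1$ and $\kappa_1=3$, and \eqref{eq:signature} returns its signature $-7$.
\end{example}

Theorem \ref{thm:cyclotomic} and Proposition \ref{prop:signature} together give the following case of $(C_n)$.

\begin{theorem}\label{thm:even}
For every $\varepsilon>0$ there is an integer $n_1(\varepsilon)$ such that every Fano cohomology projective space of even dimension $n\ge n_1(\varepsilon)$ and index at least $n^\varepsilon$ is isomorphic to $\p^n$.
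\end{theorem}

\subsection{Compactifications of homology cells}

Let $M$ be a connected compact K\"ahler $n$-fold and $D\subset M$ a smooth connected divisor. Following \cite{LP25}, we call $M\setminus D$ a \emph{homology cell} if $H_k(D,\Z)\to H_k(M,\Z)$ is bijective for $k\le2n-2$. Since $H_k(M,D;\Z)\cong H^{2n-k}(M\setminus D,\Z)$, this holds whenever $M\setminus D$ has the integral homology of a point. The next theorem thus contains both $(A_n)$ and $(B_n)$.

\begin{theorem}\label{thm:cells}
There is an integer $n_0$ such that, if $n\ge n_0$ and $M\setminus D$ is a homology cell, then $M\cong\p^n$ and $D$ is a hyperplane.
\end{theorem}

\begin{proof}
By a theorem of Fujita (\cite[Theorem 2]{Fuj80}; see also \cite[Theorem 2.2]{LP25}), the class $x=c_1(\cO_M(D))$ is ample, and
\[
H^*(M,\Z)=\Z[x]/(x^{n+1}),\qquad H^*(D,\Z)=\Z[x]/(x^n).
\]
Identify the Chern classes with integers, and put $r=c_1(M)$. We recall Peternell's computation of $r$ \cite[Proposition 3.3]{LP25}. The identity of Libgober and Wood \cite[Corollary 2.5]{LW90}, applied to $M$ and to $D$, gives
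\[
r\,c_{n-1}(M)=\tfrac12n(n+1)^2,\qquad(r-1)\,c_{n-2}(D)=\tfrac12(n-1)n^2 .
\]
By adjunction, $c_{n-1}(M)=n+c_{n-2}(D)$. Eliminating $c_{n-1}(M)$ and $c_{n-2}(D)$ yields
\[
(r-n-1)(2r-n-1)=0.
\]

Suppose that $r=(n+1)/2$. Then $n$ is odd, and $D$ is a Fano cohomology projective space of even dimension $n-1$ and index $(n-1)/2$. For large $n$, Theorem \ref{thm:even} with $\varepsilon=1/2$ gives $D\cong\p^{n-1}$. This is impossible, because $\p^{n-1}$ has index $n$. Hence $r=n+1$, so $M\cong\p^n$ by \cite{KO73}. The class of $D$ generates $H^2(M,\Z)$, so $D$ is a hyperplane.
\end{proof}

Two cases of $(C_n)$ in large dimension are out of reach of our argument. For small index, truncations such as the one in Example \ref{ex:index-one} would have to be excluded. For odd $n$ and large index, Theorem \ref{thm:cyclotomic} applies but the signature gives no information, and what remains is the following.

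\begin{question}
Let $M$ be a Fano cohomology projective space of odd dimension whose polynomial $h$ is a product of cyclotomic polynomials. Is $h=1$?
\end{question}

\end{document}
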